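\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[square]{natbib}

\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\def \p {\mathfrak p}
\def \q {\mathfrak q}
\def \fa {\mathfrak a}
\def \fb {\mathfrak b}
\def \ff {\mathfrak f}
\def \Q {\mathbb Q}
\def \R {\mathbb R}
\def \Z {\mathbb Z}
\def \F {\mathbb F}
\def \Ql {\mathbb Q_\ell}
\def \Gal {\operatorname{Gal}}
\def \Frob {\operatorname{Frob}}
\def \tr {\operatorname{tr}}
\def \Nm {\mathrm N}

\begin{document}

\title[Point Counts Modulo $p$]{Point Counts Modulo $p$ for Varieties with Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We find the distribution, as $p$ varies, of the number of $\F_p$-points of a variety with complex multiplication modulo $p$ or a fixed power of $p$. On each connected component of the $\ell$-adic monodromy group, either the cohomology of high degree contributes nothing or the residues are equidistributed with a power saving. This applies to Fermat hypersurfaces and to CM abelian varieties of dimension at least three.
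\end{abstract}

\maketitle

We consider the residue of $\#X(\F_p)$ modulo $p$, for a fixed smooth projective variety $X$ and a varying prime $p$. Cohomology of degree at most two contributes $O(p)$ to the count. Serre, Katz, and Ogus used this to produce ordinary primes for abelian surfaces \citep[pp.370-372]{ogus82}, and Sawin used it to find their density \citep{sawin16}. From degree three on, the traces of Frobenius can be much larger than $p$, and their residues are expected to be uniformly distributed unless they are forced to vanish. The usual heuristics for non-ordinary primes rest on this expectation \citep{gouvea97}, and there are parallel conjectures for Fermat quotients \citep{katz15}. It does not follow from the Sato--Tate law, since the residue depends on the normalized trace at scale $p^{-1/2}$ or finer, and we know of no published proof for any variety. For Ramanujan's $\tau(p)$, it was shown only recently that the residue is nonzero for a positive proportion of primes \citep{delta26}.

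In this paper we settle the question for all varieties with complex multiplication, modulo any fixed power of $p$. The point is that $\#X(\F_p)/p$ is a Laurent polynomial in the conjugates of a generator of a prime ideal, and the poles of this Laurent polynomial survive any number of differentiations. So the methods of van der Corput and Vinogradov apply. As in \citep{fimr}, we run the latter over ideals, with generators in a fundamental domain for the units. Without complex multiplication the question remains open. Our only result there is Theorem \ref{density}, which allows arbitrary cohomology in low degree and gives the density of the primes where the residue vanishes.

\vspace{10pt}

Let $K$ be a number field. Fix an integer $k\geq 1$, a prime $\ell$, and an isomorphism $\overline{\Q}_\ell\cong\mathbb C$. For $1\leq j\leq s$, let $n_j$ be an integer and let $V_j=H^{w_j}(X_{j,\overline K},\Ql)$, with $X_j$ smooth and projective over $K$. We consider only primes $\p\nmid\ell$ of $K$ where every $X_j$ has good reduction, and we write $q$ for the norm of $\p$. Frobenius elements are geometric. Put
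\[ t_w(\p)=\sum_{w_j=w}n_j\tr(\Frob_\p,V_j),\qquad t(\p)=\sum_w t_w(\p).\]
By \citep{deligne74}, the traces are integers and the eigenvalues on $V_j$ have absolute value $q^{w_j/2}$. If the $V_j$ are the cohomology groups of one variety $X$ and $n_j=(-1)^{w_j}$, then $t(\p)=\#X(\F_\p)$.

Let $G$ be the Zariski closure, over $\overline{\Q}_\ell$, of the image of $\Gal(\overline K/K)$ acting on the semisimplification of $V_1\oplus\dots\oplus V_s\oplus\Ql(-1)$. Let $\chi$ be the character of $G$ on the last summand, so that $\chi(\Frob_\p)=q$. A prime \emph{belongs to} a connected component $C$ of $G$ if one of its Frobenius elements lies in $C$. We say $V_j$ is \emph{CM} if an open subgroup of $\Gal(\overline K/K)$ acts on its semisimplification through an abelian group. This holds for the cohomology of CM abelian varieties and of diagonal hypersurfaces \citep{weil52}.

\begin{theo}\label{main} Suppose every $V_j$ is CM, and let $C$ be a connected component of $G$. Suppose that $q^k\nmid t_w(\p)$ for at least one $w>2k$ and one prime $\p$ belonging to $C$. Let $P(x)$ be the set of primes of norm at most $x$ belonging to $C$. Then there is $\delta>0$ such that, uniformly over intervals $I\subseteq\R/\Z$,
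\[ \#\left\{\p\in P(x): \frac{t(\p)}{q^k}\in I\right\}=|I|\,\#P(x)+O(x^{1-\delta}).\]
The same holds if $t(\p)$ is multiplied by a fixed real number $\theta\neq0$, and if $P(x)$ is restricted to the primes with a given Frobenius class in a fixed finite Galois extension of $K$.
\end{theo}

On a component where the hypothesis fails, $t(\p)/q^k$ is congruent modulo $1$ to $t_{2k}(\p)/q^k+O(q^{-1/2})$. The main term is a normalized trace, and its distribution is given by Hecke's equidistribution theorem \citep{hecke20}. So the limiting distribution is determined on every component.

The proof uses an estimate for Hecke characters, which we state now and prove at the end of the paper. Let $F$ be a number field of degree $n$. For $m\in\Z^n$, indexed by the embeddings $\tau\colon F\to\mathbb C$, write $\alpha^m=\prod_\tau\tau(\alpha)^{m_\tau}$ and $\deg m=\sum_\tau m_\tau$. An algebraic Hecke character $\psi$ modulo $\ff$ has \emph{type} $m$ if $\psi((\alpha))=\alpha^m$ for all totally positive $\alpha\equiv1\bmod\ff$. We call the $m_\tau$ its \emph{exponents}. Its \emph{weight} is the integer $w=2\deg m/n$, and $|\psi(\fa)|=\Nm\fa^{w/2}$. Write $e(z)=e^{2\pi iz}$.

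\begin{prop}\label{sum} Let $\psi_1,\dots,\psi_b$ be algebraic Hecke characters of $F$ modulo $\ff$, of distinct types, and let $\Phi=\sum c_i\psi_i$ with $c_i\in\mathbb C^\times$. Suppose $\psi_1$ has positive weight and a negative exponent. Let $\mathcal K$ be a narrow ray class modulo $\ff$ such that $\Phi(\q)$ is real for all but finitely many primes $\q\in\mathcal K$. Then there is $\delta>0$ such that, uniformly for $1\leq h\leq x$,
\[ \sum_{\q\in\mathcal K,\ \Nm\q\leq x}e(h\Phi(\q))\ll x^{1-\delta}.\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}] The group $G^0$ is reductive and commutative, so it is a torus. Let $L_0/K$ be the extension with Galois group $G/G^0$. Let $L\supseteq L_0$ be a finite Galois extension of $K$, let $\sigma\in\Gal(L/K)$ map to $C$, and let $F$ be the fixed field of $\sigma$. It is enough to prove the estimate, for every such $L$ and $\sigma$, over the primes whose Frobenius class in $\Gal(L/K)$ is that of $\sigma$.

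We first write $t$ in terms of Hecke characters of $F$. Decompose the semisimplification of $V_j\otimes\overline\Q_\ell$ into eigenspaces $V_{j,\mu}$ for the characters $\mu$ of $G^0$. All elements of $C$ permute these characters in the same way, and only the fixed ones contribute to the trace. From now on $\mu$ is a fixed character that occurs in some $V_j$.

Choose $\gamma\in C$, and let $d$ be the order of $C$ in $G/G^0$. Extend $\mu$ to a character $\tilde\mu$ of the group generated by $C$, by taking $\tilde\mu(\gamma)$ to be a $d$th root of $\mu(\gamma^d)$. Then for $g\in C$,
\[ \sum_j n_j\tr(g,V_{j,\mu})=c_\mu\tilde\mu(g)\]
with a constant $c_\mu$. The eigenvalues of $\gamma/\tilde\mu(\gamma)$ on $V_{j,\mu}$ are roots of unity, so $c_\mu$ is an algebraic integer.

We can view $\tilde\mu$ as a character of $\Gal(\overline K/F)$. Its restriction to $\Gal(\overline K/L)$ is a subquotient of some $V_j\otimes\overline\Q_\ell$, so it is Hodge--Tate \citep{faltings88}. Hence it comes from an algebraic Hecke character $\psi_\mu$ of $F$ \citep[Chapter III]{serre68}. The weight of $\psi_\mu$ is $w_j$. Its exponents are the Hodge--Tate weights of $\mu$, normalized so that $\chi$ has Hodge--Tate weight $1$. In particular the weight and the set of exponents do not depend on $L$ or $\sigma$. Distinct $\mu$ give distinct types: otherwise their ratio would have finite order on $\Gal(\overline K/L)$, whose image is Zariski dense in the torus $G^0$.

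If $\q$ is a prime of $F$ of residue degree one over $\p$, with Frobenius $\sigma$ in $L/F$, we obtain
\begin{equation}\label{hecke} \frac{t_w(\p)}{q^k}=\sum_{\psi_\mu\text{ of weight }w}c_\mu\frac{\psi_\mu(\q)}{\Nm\q^k}.\end{equation}

Call $\mu$ \emph{polar} if $c_\mu\neq0$ and $\psi_\mu$ has weight greater than $2k$ and an exponent less than $k$. We claim there is a polar $\mu$. To see this take $L=L_0$, so that \eqref{hecke} applies to every prime belonging to $C$. A Hecke character with nonnegative exponents takes algebraic integer values on integral ideals, because some power of the ideal has a totally positive generator congruent to $1$ modulo the conductor. So if no $\mu$ were polar, the rational number \eqref{hecke} would be an algebraic integer for all $w>2k$, contrary to the hypothesis. This is our only use of that hypothesis.

Return to a general $L$, and put $\Phi=\theta\sum_\mu c_\mu\psi_\mu\Nm^{-k}$. For polar $\mu$, the character $\psi_\mu\Nm^{-k}$ has positive weight and a negative exponent. The extension $L/F$ is cyclic. So for a suitable modulus $\ff$, the primes $\q\nmid\ff$ with Frobenius $\sigma$ are those in a union of narrow ray classes. At all but finitely many of them $\Phi(\q)$ is real, since the traces of $\Frob_\q$ on the $V_j$ are integers. Thus Proposition \ref{sum} applies to each of these classes.

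Only $O(x^{1/2})$ primes $\q$ of norm at most $x$ have residue degree greater than one over $K$. Each $\p$ that is unramified in $L$ and has the Frobenius class of $\sigma$ lies below the same number of the remaining $\q$, namely the index of $\langle\sigma\rangle$ in its centralizer. Summing over these $\p$ of norm at most $x$, we get
\[ \sum_\p e\left(\frac{h\theta\,t(\p)}{q^k}\right)\ll x^{1-\delta}\qquad(1\leq h\leq x).\]
The Erd\H{o}s--Tur\'an inequality now gives the theorem, with a smaller $\delta$. \end{proof}

On the identity component, the answer can be read from the Hodge numbers:

\begin{cor}\label{hodge} Let the $V_j$ be the cohomology groups of a smooth projective variety $X$, and suppose they are CM. Let $W$ be the set of $w>2k$ such that $h^{r,w-r}(X)\neq0$ for some $r<k$. As $\p$ runs over the primes belonging to $G^0$, the vector
\[ \left(\tr(\Frob_\p,H^w(X_{\overline K},\Ql))/q^k\right)_{w\in W}\]
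is equidistributed in $(\R/\Z)^W$. If $W$ is nonempty, then $\#X(\F_\p)/q^k$ is equidistributed in $\R/\Z$, with the error term of Theorem \ref{main}. \end{cor}

\begin{proof} Take any integers $n_j$ such that $n_j\neq0$ for some $j$ with $w_j\in W$. By the Hodge--Tate decomposition, some $\mu$ occurring in this $V_j$ has a Hodge--Tate weight less than $k$. It occurs in no other cohomology group, because the weights differ. So for $C=G^0$ we have $c_\mu=n_j\dim V_{j,\mu}\neq0$. Thus $\mu$ is polar, and the conclusion of Theorem \ref{main} holds. The first claim follows by Weyl's criterion, and the second by taking $n_j=(-1)^{w_j}$. \end{proof}

For example, let $k=1$ and let $A$ be a CM abelian variety of dimension $g\geq3$ with $G$ connected. Then $W=\{3,\dots,g\}$. So the coefficients $a_3,\dots,a_g$ of the characteristic polynomial $T^{2g}-a_1T^{2g-1}+a_2T^{2g-2}-\cdots$ of Frobenius are jointly equidistributed modulo $q$. The order of $A(\F_\p)$ is also equidistributed modulo $q$, and in particular only $O(x^{1-\delta})$ primes of norm at most $x$ are anomalous in the sense of \citep{mazur72}. The set $W$ is also nonempty for every Fermat hypersurface of dimension $r\geq3$ and degree at least $r+2$.

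For diagonal Calabi--Yau hypersurfaces, the hypothesis of Theorem \ref{main} can be checked on all components at once:

\begin{theo}\label{fermat} Let $m\geq5$, let $b_1,\dots,b_m$ be nonzero integers, and let $X$ be the hypersurface $\sum b_ix_i^m=0$ in $\mathbb P^{m-1}$ over $\Q$.

\begin{itemize}

\item For $p\not\equiv1\bmod m$, we have $\#X(\F_p)\equiv1\bmod p$.

\item Over the primes $p\equiv1\bmod m$, the numbers $\#X(\F_p)/p$ are equidistributed in $\R/\Z$, with the error term of Theorem \ref{main}.

\end{itemize}

In particular, the multinomial coefficient $(p-1)!/\left(\frac{p-1}{m}\right)!^{\,m}$ is equidistributed modulo $p$ over the primes $p\equiv1\bmod m$. \end{theo}

\begin{proof} Let $f=\sum b_ix_i^m$, and let $H_p$ be the coefficient of $(x_1\cdots x_m)^{p-1}$ in $f^{p-1}$. Summing $1-f^{p-1}$ over $\F_p^m$ gives
\[ \#X(\F_p)\equiv1+(-1)^mH_p\pmod p.\]
If $m\nmid p-1$ then $H_p=0$. If $m\mid p-1$, then $H_p$ is the multinomial coefficient times $(b_1\cdots b_m)^{(p-1)/m}$, which is nonzero modulo $p$ for large $p$.

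The cohomology outside degree $m-2$ contributes $1$ modulo $p$, so $t_{m-2}(p)\equiv(-1)^mH_p$. Hence every large prime $p\equiv1\bmod m$ belongs to a component satisfying the hypothesis of Theorem \ref{main}, with $k=1$ and $w=m-2\geq3$. We apply that theorem to one component from each conjugacy class of such components, restricting to the primes that split in $\Q(\zeta_m)$. The last claim is the case $b_1=\dots=b_m=1$. \end{proof}

For smaller $m$ the multinomial coefficient is described by the congruences of Jacobi and Gauss \citep[Chapter 9]{bew}. For $m=3$ it is congruent to $\pm a$, where $4p=a^2+27b^2$. For $m=4$ it is congruent to $4a^2$, where $p=a^2+b^2$ with $a$ odd.

If we ask only whether the residue is zero, the cohomology of low degree need not be CM. Let $u$ be the function $\chi(g)^{-k}\sum_{w_j\leq2k}n_j\tr(g,V_j)$ on $G$.

\begin{theo}\label{density} Suppose that each $V_j$ with $w_j>2k$ either is CM or has $h^{r,w_j-r}(X_j)=0$ for all $r<k$. Then the density of the set of primes with $q^k\mid t(\p)$ is the proportion of connected components $C$ of $G$ such that

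\begin{enumerate}

\item $q^k$ divides $\sum_{w>2k}t_w(\p)$ for all but finitely many $\p$ belonging to $C$, and

\item $u$ is constant on $C$.

\end{enumerate}
\end{theo}

\begin{proof} If $h^{r,w_j-r}(X_j)=0$ for all $r<k$, then $q^k$ divides the trace on $V_j$ at all but finitely many primes, because the Newton polygon lies above the Hodge polygon \citep{mazur73,katzmessing74}. So when such a $V_j$ has $w_j>2k$, we may replace $n_j$ by $0$. We then have
\[ \frac{t(\p)}{q^k}=\frac{t'(\p)}{q^k}+u(\Frob_\p),\]
where $t'$ involves only CM groups of degree greater than $2k$, and $|u(\Frob_\p)|\leq B$ for a constant $B$. Let $G'$ be the quotient of $G$ defined by these CM groups and $\Ql(-1)$. Let $C$ be a component of $G$, and let $C'$ be its image in $G'$.

Suppose first that $t'$ and $C'$ satisfy the hypothesis of Theorem \ref{main}. Belonging to $C$ is a condition on Frobenius in a finite extension, so $t'(\p)/q^k$ is equidistributed over the primes belonging to $C$, and (1) fails. We show that those with $q^k\mid t(\p)$ have density zero.

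Let $N$ be a power of $\ell$. The residue of the $\ell$-adic integer $t(\p)/q^k$ modulo $N$ depends only on the Frobenius class of $\p$ in a finite Galois extension, which we take large enough to detect the components of $G$. Fix a class consisting of primes that belong to $C$, and let $\nu$ be the residue on this class. If $t(\p)/q^k$ is an integer, then it lies in $\nu+N\Z$. So $t'(\p)/(Nq^k)$ is within $B/N$ of $\nu/N$ in $\R/\Z$. By Theorem \ref{main} with $\theta=1/N$, this happens for a proportion at most $2B/N$ of the primes in the class. Summing over the classes and letting $N\to\infty$ proves the claim.

On the other components (1) holds, and we use the argument of \citep[Theorem 1]{sawin16}. For all but finitely many primes belonging to them, $q^k\mid t(\p)$ exactly when $u(\Frob_\p)$ lies in the finite set $\Z\cap[-B,B]$. This condition is Zariski closed and invariant under conjugation. So its density is the proportion of components on which it holds identically \citep[Proposition 5.12 and Corollary 6.10]{serre11}. On such a component $u$ is constant. Conversely, suppose $u$ is a constant $c$ on a component. Then $|c|\leq B$, and $cq^k\in\Z$ for primes of two different residue characteristics, so $c\in\Z$. \end{proof}

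For instance, let $X$ be as in Theorem \ref{fermat} and let $Y$ be any smooth projective surface over $\Q$. The first case of the proof shows that $\#X(\F_p)\equiv\#Y(\F_p)\bmod p$ holds only for a density zero set of primes $p\equiv1\bmod m$.

\vspace{10pt}

It remains to prove Proposition \ref{sum}. We start with a standard form of van der Corput's estimate, in which only one derivative is controlled.

\begin{lem}\label{vdc} Let $r\geq2$ be an integer and let $0<\epsilon\leq1/2$. There is $\delta>0$ with the following property. Let $\phi$ be a smooth real function on an interval $J$ of length at most $N$, where $N\geq1$. Suppose $\lambda\leq|\phi^{(r)}|\leq4\lambda$ on $J$, where $N^{\epsilon-r}\leq\lambda\leq N^{-\epsilon}$. Then
\[ S=\sum_{z\in J\cap\Z}e(\phi(z))\ll_{r,\epsilon}N^{1-\delta}.\]
\end{lem}

\begin{proof} For $r=2$, the second derivative test gives $S\ll N\lambda^{1/2}+\lambda^{-1/2}\ll N^{1-\epsilon/2}$ \citep[Theorem 2.2]{gk}.

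For $r\geq3$, put $H=\min(N,N^{-\epsilon/2}/\lambda)$. Then $H\geq N^{\epsilon/2}$ and $H\lambda\geq N^{\epsilon-(r-1)}$. The Weyl--van der Corput inequality \citep[Lemma 2.5]{gk} gives
\[ |S|^2\ll\frac{N^2}{H}+\frac NH\sum_{1\leq j\leq H}|S_j|,\]
where $S_j$ is the sum with phase $\phi(z+j)-\phi(z)$ over $J\cap(J-j)$. The $(r-1)$st derivative of this phase has absolute value between $j\lambda$ and $4j\lambda$. If $j\geq HN^{-\epsilon/2}$, then $N^{\epsilon/2-(r-1)}\leq j\lambda\leq N^{-\epsilon/2}$, and induction on $r$ gives a power saving in $S_j$. The smaller $j$ contribute $O(N^{2-\epsilon/2})$. \end{proof}

Next we pass to sums over ideals. Let $F_\R=F\otimes\R$. The monomials $x^m$ are linearly independent functions on $F_\R^\times$. In each narrow ray class modulo $\ff$, choose a fractional ideal $\fb_0$ whose inverse is integral. The integral ideals in the class are the $\beta\fb_0$, where $\beta$ is a totally positive element of
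\[ \mathcal L=\{\beta\in\fb_0^{-1}:\beta\equiv1\bmod\ff\},\]
which is a coset of the lattice $\ff\fb_0^{-1}$. By \citep[Chapter VI, \S3]{lang94}, there is a cone $D$ of totally positive elements of $F_\R^\times$ with two properties. First, every integral ideal in the class comes from the same finite number of $\beta\in\mathcal L\cap D$. Second, $\{x\in D:\Nm x\leq1\}$ is bounded, and its boundary is covered by finitely many Lipschitz images of $[0,1]^{n-1}$. In particular $\{x\in D:1/2\leq\Nm x\leq1\}$ has compact closure in $F_\R^\times$.

\begin{lem}\label{lattice} Fix $A>0$, $0<\eta\leq1$, a finite set $\mathcal M\subset\Z^n$, and an element $m_1\in\mathcal M$ with a negative coordinate. There is $\delta>0$ with the following property. Let $R\geq1$, and let $g=\sum_{m\in\mathcal M}b_mx^m$ be real-valued on $F_\R^\times$, with
\[ |b_m|R^{\deg m}\leq R^A\ \text{ for all }m,\qquad |b_{m_1}|R^{\deg m_1}\geq R^\eta.\]
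Let $E$ be the set of $\beta\in\mathcal L\cap D$ whose norm lies in a given subinterval of $[R^n/2,R^n]$. Then, uniformly in $g$ and the subinterval,
\[ \sum_{\beta\in E}e(g(\beta))\ll R^{n-\delta}.\]
\end{lem}

\begin{proof} We may assume $R$ is large. Fix a nonzero $v\in\ff\fb_0^{-1}$, and let $\partial=\sum_\tau\tau(v)\,\partial/\partial x_\tau$ be the derivative in the direction $v$. Fix an integer $r\geq A+1$ that exceeds $\deg m$ for all $m\in\mathcal M$. Then $\partial^r$ kills each $x^m$ with $m\in\mathcal M$ that has no negative exponent.

Let $U$ be the span of the other monomials $x^m$ with $m\in\mathcal M$. The operator $\partial^r$ is injective on $U$. Indeed, a nonzero element of $U$ has a pole along some hyperplane $x_\tau=0$. Since $\tau(v)\neq0$, each application of $\partial$ raises the order of this pole by one.

Let $B$ be the maximum of $|b_m|R^{\deg m}$ over the monomials in $U$, so that $R^\eta\leq B\leq R^A$. Then
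\[ (\partial^rg)(x)=BR^{-r}g_1(x/R),\]
where $g_1=\partial^rg_0$ for some $g_0\in U$ whose largest coefficient has absolute value $1$. Multiplying $g_1$ by a fixed power of $\prod_\tau x_\tau$ gives a real polynomial $Q$ on $F_\R$, of degree at most a constant $d\geq 1$. By injectivity, the largest coefficient of $Q$ is bounded above and below by positive constants. So by \citep{bg73}, the part of a fixed ball where $|Q|\leq\rho$ has volume $O(\rho^{1/d})$.

Put $\kappa=\eta/(8r)$, and call $\beta\in E$ \emph{bad} if $|g_1(\beta/R)|<R^{-\kappa}$. For bad $\beta$ we have $Q\ll R^{-\kappa}$ at all points within $O(1/R)$ of $\beta/R$. Comparing volumes, the number of bad $\beta$ is $O(R^{n-\kappa/d})$.

Let $N=\lfloor R^{1-2\kappa}\rfloor$. By the Lipschitz property of the boundary, $E$ and $E+zv$ differ in $O(NR^{n-1})$ points for $1\leq z\leq N$. Hence
\begin{equation}\label{shift} \sum_{\beta\in E}e(g(\beta))=\frac1N\sum_{\beta\in E}\sum_{z=1}^Ne(g(\beta+zv))+O(R^{n-2\kappa}).\end{equation}

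Suppose $\beta$ is not bad, and put $\phi(z)=g(\beta+zv)$. For $0\leq z\leq N$, the point $(\beta+zv)/R$ stays in a fixed compact subset of $F_\R^\times$, and the value of $g_1$ there changes by $O(R^{-2\kappa})$. So $\lambda\leq|\phi^{(r)}|\leq4\lambda$ on $[0,N]$, where $\lambda=|\phi^{(r)}(0)|/2$ satisfies
\[ R^{\eta-\kappa-r}\ll\lambda\ll R^{A-r}\leq R^{-1}.\]
Since $N^{\eta/2-r}\ll R^{3\eta/4-r}$ and $\kappa<\eta/4$, Lemma \ref{vdc} applies with $\epsilon=\eta/2$. It saves a power of $R$ in the inner sum of \eqref{shift}. We bound the terms with bad $\beta$ trivially. \end{proof}

\begin{proof}[Proof of Proposition \ref{sum}] Let $\psi_i$ have type $m_i$ and weight $\omega_i$, so $\omega_1\geq1$. For a fractional ideal $\mathfrak c\in\mathcal K$, put
\[ f_{\mathfrak c}(x)=\sum_ic_i\psi_i(\mathfrak c)x^{m_i}.\]
Then $\Phi(\beta\mathfrak c)=f_{\mathfrak c}(\beta)$ for totally positive $\beta\equiv1\bmod\ff$.

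We first check that $f_{\mathfrak c}$ is real-valued on $F_\R^\times$. Characters modulo $\ff$ of the same type are proportional on $\mathcal K$. So on $\mathcal K$ we can write $\Phi-\overline\Phi$ as a combination of algebraic Hecke characters of distinct types. It vanishes at almost all primes of $\mathcal K$. By Chebotarev's theorem, the same combination of the associated $\ell$-adic characters vanishes on a coset of an open subgroup of $\Gal(\overline F/F)$. These characters remain distinct on every open subgroup, so by linear independence of characters all the coefficients are zero. This says that $f_{\mathfrak c}=\overline{f_{\mathfrak c}}$.

For an integral ideal $\mathfrak n$, let $\mathcal E(\mathfrak n)=e(h\Phi(\mathfrak n))$ if $\mathfrak n\in\mathcal K$ and $y/2<\Nm\mathfrak n\leq y$, and let $\mathcal E(\mathfrak n)=0$ otherwise. Let $\Lambda$ be the von Mangoldt function on ideals. We may discard the norms below $x^{1/2}$ and the higher prime powers. So by dyadic subdivision and partial summation, it suffices to show
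\[ \sum_{\mathfrak n}\Lambda(\mathfrak n)\mathcal E(\mathfrak n)\ll y^{1-\delta}\qquad\text{for large $y$ and }1\leq h\leq y^2.\]

We use Vaughan's identity \citep[\S13.4]{ik}, which is formal and so holds for ideals. Write $\mu_F$ for the M\"obius function, and let the superscripts $\leq$ and $>$ denote restriction to norms at most, or greater than, $y^{1/3}$. On ideals of norm greater than $y^{1/3}$, the identity reads
\[ \Lambda=\mu_F^{\leq}*\log\Nm-(\mu_F^{\leq}*\Lambda^{\leq})*1+\mu_F^{>}*(\Lambda^{>}*1).\]
Split the two variables in each convolution into ray classes and dyadic ranges, and remove the logarithm by partial summation. We are left with $O(\log^2y)$ sums
\[ T=\sum_{M<\Nm\fa\leq2M}\ \sum_{R^n/2<\Nm\fb\leq R^n}a(\fa)\,b(\fb)\,\mathcal E(\fa\fb).\]
Here $\fa$ and $\fb$ lie in fixed classes with product $\mathcal K$, we have $MR^n\asymp y$ and $R^n\gg y^{1/3}$, and the coefficients are $O(y^\epsilon)$ for every $\epsilon>0$. Moreover, either $b$ is the indicator function of an interval of norms, or $M\gg y^{1/3}$. We write $\fb=\beta\fb_0$ with $\beta\in\mathcal L\cap D$.

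Case 1: $b$ is the indicator function of an interval of norms. For fixed $\fa$, the sum over $\beta$ has the phase $g=hf_{\fa\fb_0}$. Its coefficients satisfy
\[ |b_{m_i}|R^{\deg m_i}\asymp h\,(MR^n)^{\omega_i/2}\asymp h\,y^{\omega_i/2}.\]
These are at most a fixed power of $R$, and the one with $i=1$ is $\gg y^{1/2}$. Since $R\ll y$, Lemma \ref{lattice} applies with $\eta=1/4$. It gives $T\ll y^\epsilon MR^{n-\delta}$.

Case 2: $M\gg y^{1/3}$. By the Cauchy--Schwarz inequality,
\[ |T|^2\ll y^\epsilon R^n\sum_{\fa,\fa'}\Big|\sum_{\fb}\mathcal E(\fa\fb)\overline{\mathcal E(\fa'\fb)}\Big|.\]
The inner sum runs over an interval of norms and has the phase $g=h(f_{\fa\fb_0}-f_{\fa'\fb_0})$. Its coefficients obey the same upper bounds as in Case 1. If $|\Nm\fa-\Nm\fa'|\geq My^{-1/8}$, then
\[ |\psi_1(\fa)-\psi_1(\fa')|\geq\big|(\Nm\fa)^{\omega_1/2}-(\Nm\fa')^{\omega_1/2}\big|\gg M^{\omega_1/2}y^{-1/8}.\]
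So $|b_{m_1}|R^{\deg m_1}\gg y^{3/8}$, and Lemma \ref{lattice} again applies with $\eta=1/4$. There are $O(y^\epsilon)$ ideals of each norm, so the number of other pairs is $O(M^2y^{\epsilon-1/8})$. We bound their inner sums trivially and obtain
\[ |T|^2\ll y^\epsilon M^2R^{2n}\big(R^{-\delta}+y^{-1/8}\big).\]

Since $R^n\gg y^{1/3}$, both cases save a fixed power of $y$ once $\epsilon$ is small enough. \end{proof}

\end{document}
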